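\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\LL}{{}^L}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Gr}{\mathrm{Gr}}
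\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\semis}{\mathrm{ss}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}

\title{Monodromy in the Fargues--Scholze Correspondence for Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p$-adic unitary groups, the Fargues--Scholze correspondence is known to be the semi-simplification of the classical local Langlands correspondence. We remove the semi-simplification. The spectral action attaches to every sheaf on $\Bun_G$ a closed set of $L$-parameters, its support. For $p$ odd and any unitary group over any finite extension of $\Q_p$, we show that the classical parameter of an irreducible representation $\pi$, with its monodromy operator, is the largest Frobenius-semisimple parameter lying in the support of every representation that surjects onto $\pi$. We deduce that the spectral action on the Whittaker sheaf is faithful on the tautological vector bundles.
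\end{abstract}

\maketitle

\section{Introduction}

Let $F/\Q_p$ be a finite extension, let $E/F$ be a quadratic extension, and let $G=\U_n$ be the unitary group of an $n$-dimensional Hermitian space over $E$. Mok \cite{Mok} and Kaletha--M\'inguez--Shin--White \cite{KMSW} attach to each irreducible smooth representation $\pi$ of $G(F)$ a parameter $W_F\times\SL_2(\C)\to\LL G(\C)$. Fixing $\ell\neq p$ and an isomorphism $\Ql\simeq\C$, we view it as a continuous Frobenius-semisimple homomorphism
\[ \phi_\pi: W_F\to\LL G(\Ql). \]
The $\SL_2$-factor is then recorded by the monodromy operator $N$ of $\phi_\pi$.

Fargues and Scholze \cite{FS} attach to $\pi$ a semisimple parameter $\phi^{\FS}_\pi$, using the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve. The identity
\begin{equation}\label{eq:ss}
\phi_\pi^{\FS}=\phi_\pi^{\semis}
\end{equation}
was proved by Bertoloni Meli--Hamann--Nguyen \cite[Theorem 1.1]{BMHN} for $n$ odd, $F=\Q_p$ and $E$ unramified. Peng \cite{Peng} proved it for all $n$ when $p>2$ and $E/\Q_p$ is unramified. Daniels--van Hoften--Kim--Zhang \cite[Theorem II]{DvHKZ} proved it in general; see also Shen--Wu \cite{ShenWu}.

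The identity \eqref{eq:ss} does not involve $N$. For example, it does not distinguish the trivial representation from the Steinberg representation. The reason is that $\phi^{\FS}_\pi$ is defined through $\widehat G$-invariant functions on the scheme $Z=Z^1(W_F,\widehat G)$ of $\ell$-adic parameters, and these only separate closed orbits. It is natural to ask whether $\phi_\pi$ itself can be read off from $\Bun_G$. We show that it can, once invariants are replaced by covariants.

A \emph{covariant} is a $\widehat G$-equivariant morphism $f:Z\to V$ to an algebraic representation of $\widehat G$. For a sheaf $A$ on $\Bun_G$, the spectral action of \cite[Chapter X]{FS} turns $f$ into a map $f\star A:A\to T_VA$, where $T_V$ is the Hecke operator. We put
\[ \Supp(A)=\{\phi\in Z(\Ql)\ :\ f(\phi)=0\text{ for every covariant $f$ with }f\star A=0\}. \]
This set is closed and stable under conjugation. A smooth representation of $G(F)$ is a sheaf on the open stratum $\Bun_G^1$, which we extend by zero. For $\pi$ irreducible we put
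\[ \Sigma(\pi)=\bigcap_{\Pi\twoheadrightarrow\pi}\Supp(\Pi), \]
where $\Pi$ runs over the smooth representations having $\pi$ as a quotient.

Each point of $Z$ restricts to an $n$-dimensional Weil--Deligne representation of $W_E$. We write $\phi'\preceq\phi$ if $\phi'$ and $\phi$ have the same semi-simplification and, for every irreducible representation $\rho$ of $W_E$ and every $k\geq1$, the rank of $N^k$ on the generalized $\rho$-isotypic part is no larger for $\phi'$ than for $\phi$. This is a partial order on conjugacy classes of Frobenius-semisimple parameters. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $p$ be odd, and let $F$, $E$, $n$ and the Hermitian space be arbitrary. Let $\pi$ be an irreducible smooth representation of $G(F)$.
\begin{enumerate}
\item We have $\phi_\pi\in\Supp(\Pi)$ for every smooth representation $\Pi$ having $\pi$ as a quotient.
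\item If $\Pi$ is the standard module of $\pi$, then $\phi'\preceq\phi_\pi$ for every $\phi'\in\Supp(\Pi)$.
\end{enumerate}
Consequently $\phi_\pi$ is, up to conjugacy, the largest Frobenius-semisimple element of $\Sigma(\pi)$.
\end{theorem}

The set $\Sigma(\pi)$ is defined purely in terms of $\Bun_G$. Its smallest Frobenius-semisimple element is $\phi_\pi^{\FS}$, and the theorem says that the largest one is the classical parameter, monodromy included.

Theorem \ref{thm:main} stands to \eqref{eq:ss} as the theorem of Taylor--Yoshida \cite{TY} stands to semisimple local-global compatibility. For $\GL_n$, Dat \cite{Dat} realized the monodromy operator in the cohomology complex of the Lubin--Tate tower, and we use his result. Over local function fields, the Fargues--Scholze parameter has been lifted to a full parameter \cite{GHS}, \cite[Theorem B]{LH}. There $N$ is chosen by requiring purity, and is not extracted from the Hecke action. Statements about supports like ours are suggested by the categorical conjectures of \cite{FS,Hel,Zhu}; see \cite{BMK} for the spectral side. Hansen--Mann \cite{HM} have a conditional program for proving those conjectures. We assume no part of them.

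We now indicate the proof, which takes \eqref{eq:ss} as an input. Part (2) is local. A Hecke operator applied to a representation induced from $P$ has a filtration indexed by degrees of $P$-bundles. We arrange that the relevant minors of $N^k$ take values in a bundle all of whose degrees are positive. Such a bundle moves the standard module off the semistable locus, so these minors act by zero.

Part (1) reduces to square-integrable $\pi$. The orbit of $\phi_\pi$ is then the non-vanishing locus of a section $\vartheta$ of a line bundle $L$, built from determinants of powers of $N$, and we must show that no power of $\vartheta$ kills $\pi$. A Shimura variety controls one minuscule Hecke operator, while the powers of $\vartheta$ involve arbitrarily many. To bridge this gap we work modulo the sheaves that the powers of $L$ push to infinity in $\Bun_G$. Purity of the cohomology of a single kind of Shimura variety shows that, in this quotient, $\vartheta$ is \emph{invertible} on one well chosen member of the $L$-packet. Invertibility passes to all powers and to all Hecke translates. As in \cite{BMHN}, the theorem of Hansen--Kaletha--Weinstein \cite{HKW} then reaches the rest of the packet.

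\begin{remark}
The hypothesis $p>2$ is used only to quote basic uniformization in Proposition \ref{prop:global}. Part (2) is proved for all $p$. For $p=2$ we obtain part (1) only conditionally on that uniformization. We do not determine which points with non-semisimple Frobenius lie in $\Sigma(\pi)$.
\end{remark}

As an application, suppose that $G$ is quasi-split, and let $\mc W_\psi$ be the compactly induced Whittaker representation. Let $C_V$ be the vector bundle on $[Z/\widehat G]$ defined by $V\in\Rep(\widehat G)$. The categorical conjecture \cite[Conjecture X.1.4]{FS} predicts that $C\mapsto C\star\mc W_\psi$ is fully faithful.

\begin{theorem}\label{thm:whittaker}
Let $p$ be odd and $G$ quasi-split. Then $\Supp(\mc W_\psi)=Z(\Ql)$, and for all $V,V'\in\Rep(\widehat G)$ the map $\Hom(C_V,C_{V'})\to\Hom(T_V\mc W_\psi,T_{V'}\mc W_\psi)$ is injective.
\end{theorem}

In \S\ref{s:LLC} we recall the two correspondences, study the spectral action on induced representations, and isolate the global input. We prove Theorem \ref{thm:main} in \S\ref{s:proof}. In \S\ref{s:applications} we prove Theorem \ref{thm:whittaker} and treat odd unitary similitude groups.

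\section*{Conventions and Notations}

Coefficients are in $\Ql\simeq\C$, with the positive square root of $p$. Uniformizers correspond to geometric Frobenius elements. We write $I_P$ and $r_P$ for normalized parabolic induction and restriction, and $\delta_P$ for the modulus character. The symbols $\times$ and $\rtimes$ denote induction for general linear and unitary groups.

The groups that occur are products of groups $\U_n$ and $\Res_{E/F}\GL_n$. For either of these two, $\std$ is the standard $n$-dimensional representation of $\widehat G\times W_E$. A Frobenius-semisimple parameter is determined up to conjugacy by the resulting representation of $W_E$ \cite[Theorem 8.1]{GGP}.

For an irreducible smooth representation $\rho$ of $W_E$, put $\rho(y)=\rho\otimes|\cdot|^y$. The \emph{exponent} of $\rho$ is the real number $y$ for which $\rho(-y)$ is bounded. A \emph{segment} is a set $\{\rho,\rho(1),\dots,\rho(k)\}$, and its \emph{centre} is the mean of its exponents. Indecomposable Frobenius-semisimple Weil--Deligne representations correspond to segments, with $N$ carrying $\rho(j)$ to $\rho(j+1)$. So do essentially square-integrable representations of general linear groups. For any Weil--Deligne representation $H$, let $H_y$ be the part of exponent $y$. We call $H$ \emph{pure} if its exponents lie in $\frac12\Z$ and $N^{2y}:H_{-y}\to H_y$ is bijective for all $y>0$. Extensions of pure representations are pure.

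We put $\mc D(G)=\mathrm D_{\mathrm{lis}}(\Bun_G,\Ql)$. For $b\in B(G)$, the \emph{stalk} $A_b$ is the restriction of $A$ to $\Bun_G^b$. It is a complex of smooth representations of $G_b(F)$. Conversely, we identify such a complex with its extension by zero. For $b$ basic, the isomorphism $\Bun_{G_b}\simeq\Bun_G$ commutes with Hecke operators, so any basic stratum may be taken as the base point. For $\U_n$ there are two basic strata, one for each Hermitian space of dimension $n$.

\section{The Local Langlands Correspondence for Unitary Groups}\label{s:LLC}

\subsection{The Correspondence of Mok and Kaletha--M\'inguez--Shin--White}

Let $G=\U_n$. We write $\Pi_\phi$ for the union of the $L$-packets of $\phi$ on the two basic strata. The Levi factor of a maximal parabolic subgroup $P$ is $\Res_{E/F}\GL_k\times\U_{n-2k}$, and we write its irreducible representations as $\tau\otimes\pi_0$. A square-integrable representation $\pi$ is \emph{strongly positive} if, for every maximal $P$ and every constituent $\tau\otimes\pi_0$ of $r_P(\pi)$, all exponents of $\phi_\tau$ are strictly positive.

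\begin{theorem}\label{thm:classical}
Let $\pi$ be an irreducible smooth representation of $G(F)$.
\begin{enumerate}
\item The representation $\pi$ is tempered if and only if $\phi_\pi$ is pure, and square-integrable if and only if $\phi_\pi$ is discrete.
\item The standard module of $\pi$ is $\tau_1\times\dots\times\tau_t\rtimes\pi_0$, where $\pi_0$ is tempered and the $\tau_j$ correspond to the segments of $\phi_\pi$ with positive centre, listed by decreasing centre.
\item There are a parabolic subgroup $P$ with Levi factor $M$ and an essentially square-integrable representation $\sigma$ of $M(F)$ such that $\pi\hookrightarrow I_P(\sigma)$ and $\phi_\pi$ is the image of $\phi_\sigma$.
\item If $\phi$ is discrete, then $\Pi_\phi$ has a strongly positive member.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (1)--(3) follow from \cite{Mok}, \cite[Theorem 1.6.1]{KMSW} and the Langlands classification; see also \cite[Theorem 2.5.1]{CZ}. For (4), the square-integrable representations of the two groups with Jordan blocks $\phi$ are indexed by all sign functions on the set of segments of $\phi$ \cite[\S8]{Moe}, \cite{MR}. The segments of $\phi$ form chains under inclusion. Choose signs that alternate along each chain. The associated admissible triple is of alternated type, so the representation is strongly positive \cite[\S\S2, 7]{MT}.
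\end{proof}

A Frobenius-semisimple parameter is pure exactly when all its segments have centre $0$. It is then determined by its semi-simplification.

\subsection{The Correspondence of Fargues--Scholze}

\subsubsection{Sheaves of finite length}

Fix a semisimple parameter $\lambda$. Let $\mc D_\lambda\subset\mc D(G)$ be the triangulated subcategory generated by the irreducible representations, on all strata, whose Fargues--Scholze parameter is $\lambda$. Its objects are the compact, universally locally acyclic sheaves all of whose constituents have parameter $\lambda$. So it is stable under direct summands and Hecke operators \cite[Theorem IX.2.2]{FS}. For $B,A\in\mc D_\lambda$ the complex $\RHom(B,A)$ is perfect, and we write $\chi(B,A)$ for its Euler characteristic.

\begin{theorem}[{\cite[Theorem 1.0.2]{HKW}}]\label{thm:HKW}
Let $\phi$ be a discrete parameter of $\U_n$ and let $\pi,\pi'\in\Pi_\phi$. There is $V\in\Rep(\widehat G)$ with $\chi(\pi',T_V\pi)\neq0$.
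\end{theorem}

\begin{proof}
Up to contragredients, the cited theorem computes the class of the basic stalk of $T_V\pi$ modulo non-elliptic virtual representations. It is a sum of members of $\Pi_\phi$. The coefficient of $\pi'$ is the multiplicity in $V$ of a character of the finite group $S_\phi=Z_{\widehat G}(\phi)$, which depends only on $\pi$ and $\pi'$. Every character of $S_\phi$ occurs in some $V$. Finally, the Euler--Poincar\'e pairing kills non-elliptic classes, and square-integrable representations are orthonormal for it \cite[\S III.4]{SS}.
\end{proof}

For a maximal parabolic subgroup $P$ of $\U_n$, call $\tau\otimes\pi_0$ \emph{positive} if $\det\phi_\tau$ has strictly positive exponent. We use the same word for its Fargues--Scholze parameter and for $I_P(\tau\otimes\pi_0)$.

\begin{lemma}\label{lem:tempered}
Let $\phi$ be a discrete parameter of $\U_n$, let $\lambda=\phi^{\semis}$, and let $C\in\mc D_\lambda$ be supported on one basic stratum.
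\begin{enumerate}
\item Put $C^{\natural}=\bigoplus_{\pi'\in\Pi_\phi}\pi'\otimes\RHom(C,\pi')^\vee$. The cone of the natural map $C\to C^\natural$ lies in the triangulated category generated by the positive induced representations with parameter $\lambda$.
\item If $\RHom(I,C)=0$ for all positive induced representations $I$ with parameter $\lambda$, then $C$ is a direct sum of shifts of members of $\Pi_\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:ss}, only finitely many irreducible representations on this stratum have parameter $\lambda$, and the tempered ones are the members of $\Pi_\phi$. These have no higher extensions with one another, because the centre is compact \cite{Mey}. Second adjointness gives
\[ \RHom(I_P(\sigma),C)=\RHom(\sigma,r_{\overline P}C). \]
By Casselman's criterion, an irreducible $\pi'$ is tempered if and only if no $r_{\overline P}(\pi')$, with $P$ maximal, has a positive constituent.

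(1) The cone is an exact functor of $C$. It is zero for $C\in\Pi_\phi$, and it is $C[1]$ for a positive induced $C$. These objects generate. Indeed, the standard module of a non-tempered $\pi'$ is filtered by positive induced representations, and its other constituents have smaller Langlands exponent than $\pi'$.

(2) Decompose $r_{\overline P}C$ by central exponents. If its positive part were nonzero, an irreducible subrepresentation $\sigma$ of its lowest cohomology group would give $\RHom(I_P(\sigma),C)\neq0$. Since $r_{\overline P}$ is exact, all constituents of $C$ are therefore tempered. They lie in $\Pi_\phi$, and $C$ splits by the vanishing of extensions.
\end{proof}

\subsubsection{The spectral action}\label{sss:spectral}

We extend the word covariant to equivariant morphisms $f:Z\to\Hom(V,V')$. The spectral action \cite[Corollary X.1.3]{FS} gives maps $f\star A:T_VA\to T_{V'}A$. They are natural in $A$ and compatible with composition and tensor products.

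Call a covariant \emph{elementary} if it is a sum of composites of $\widehat G$-linear maps and of the automorphisms $\phi\mapsto\phi(\gamma)\otimes1$ of $U\otimes V$, where $U\in\Rep(\LL G)$ and $\gamma\in W_F$. Such an automorphism acts through the action of $\gamma$ on $T_U$. On any given connected component of $Z$, every covariant agrees with an elementary one. Indeed, evaluation at finitely many $\gamma$ embeds the component as a closed subscheme of a power of $\widehat G$ \cite[\S VIII.1]{FS}. Covariants extend to that power because $\widehat G$ is linearly reductive, and its functions are spanned by matrix coefficients.

Let $Z_\lambda\subset Z(\Ql)$ be the set of points with semi-simplification $\lambda$. Work on the component of $Z$ containing it, and let $\mf m$ be the maximal ideal of $\lambda$ in the ring of invariant functions. Let $\mc V_\lambda$ be the idempotent completion of the category whose objects are those of $\Rep(\widehat G)$ and whose morphisms are the $\mf m$-adic completions of the modules of covariants. It is a rigid symmetric monoidal category. Its objects have fibres at all points of $Z_\lambda$, and we call them \emph{bundles}.

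For $A\in\mc D_\lambda$, a power of $\mf m$ kills $A$ and all $T_VA$. Hence $\mc V_\lambda$ acts on the homotopy category of $\mc D_\lambda$ by exact functors $W\star-$. Moreover $\Supp(A)\subset Z_\lambda$. Approximating morphisms by covariants modulo a high power of $\mf m$, we get
\begin{equation}\label{eq:vanish}
\text{if $f:\mathbf 1\to W$ in $\mc V_\lambda$ and $f\star A=0$, then $f$ vanishes on $\Supp(A)$.}
\end{equation}

The bundle $\std$ carries the universal Weil--Deligne representation $(r,N)$ of $W_E$. Characteristic polynomials of covariants have invariant coefficients, so Hensel's lemma provides generalized eigenspaces in $\mc V_\lambda$. We obtain $\std=\bigoplus_y\std_y$, according to the exponent. For $\rho$ irreducible, let $\std_\rho$ be the generalized $1$-eigenspace of Frobenius on $\Hom_{I_E}(\rho,r)$. Its rank is the multiplicity of $\rho$ in $\lambda|_{W_E}$. The operator $N$ gives morphisms $\std_y\to\std_{y+1}$ and $\std_\rho\to\std_{\rho(1)}$.

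\subsubsection{Compatibility with parabolic induction}

Let $P$ be a parabolic subgroup with Levi factor $M$, and let $\mf u$ be the Lie algebra of its unipotent radical. The \emph{degree} of a $P$-bundle or an $M$-bundle is the degree of the line bundle attached to the character $\det\mf u$. A reduction of $\mc E$ to $P$ realizes $\mf u$ as a subbundle of the adjoint bundle of $\mc E$. So the degrees of the reductions of a given $\mc E$ are bounded above, and they are $\leq0$ if $\mc E$ is semistable. A reduction of degree $0$ of the trivial bundle is constant, since a subbundle of degree $0$ of a trivial vector bundle is constant.

The character $\det\mf u$ is a cocharacter of $Z(\widehat M)^{W_F}$. It grades each $V\in\Rep(\widehat G)$ as $V=\bigoplus_dV^d$, and the Hecke operator $T_{V^d}$ on $\Bun_M$ raises degrees by $d$ (see Remark \ref{rem:signs}). The restriction $f_M$ of a covariant $f$ to $Z^1(W_F,\widehat M)$ preserves the grading. If $\lambda_M$ is a semisimple parameter of $M$ with image $\lambda$, the fibre of any $W\in\mc V_\lambda$ at $\lambda_M$ is therefore graded. We call the degrees that occur the \emph{degrees of $W$ at $\lambda_M$}.

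Consider the maps $\mf p:\Bun_P\to\Bun_G$ and $\mf q:\Bun_P\to\Bun_M$. The functors $\mf p_!\mf q^*$ and $\mf q_!\mf p^*$ are studied in \cite{HI,HHS}. To have them with $\Ql$-coefficients, we use the $\ell$-adic base change of Scholze's motivic six-functor formalism \cite{Sch}, which on $\Bun_G$ gives back $\mc D(G)$ with its Hecke operators. The next proposition is a form of a construction of Braverman--Gaitsgory \cite{BG}. Compare \cite[\S IX.7]{FS} and, for Borel subgroups, \cite{Ham}.

\begin{proposition}\label{prop:filtration}
There are twists $\Eis_P$ of $\mf p_!\mf q^*$ and $\CT_P$ of $\mf q_!\mf p^*$ by powers of $\delta_P$ with the following properties.
\begin{enumerate}
\item The sheaf $T_V\Eis_P(A)$ has a finite increasing filtration whose $d$-th graded piece is $\Eis_P(T_{V^d}A)$, up to a shift which is zero for $d=0$. The sheaf $\CT_P(T_VB)$ has a finite filtration whose graded pieces are shifts of the $T_{V^d}\CT_P(B)$.
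\item An elementary covariant $f$ acts by filtered maps, and acts on the graded pieces through $f_M$.
\item If $A$ is supported in degree $0$, then $\Eis_P(A)_1=I_P(A_1)$. For a representation $\sigma$ of $M(F)$ we have $\Eis_P(\sigma)=I_P(\sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U\in\Rep(\LL G^I)$, with Satake sheaf $\mc S_U$. Let $\mc Y$ be the stack over $(\Div^1)^I$ classifying a $P$-bundle and a modification $\mc E\dashrightarrow\mc E'$ of the induced $G$-bundle. By base change, $T_U\mf p_!\mf q^*A$ is the $!$-pushforward of $\mf q^*A\otimes\mc S_U$ from $\mc Y$.

At each geometric point of $\mc Y$, the reduction of $\mc E$ induces one of $\mc E'$. The locus where the degree goes up by at most $d$ is open, and the disjoint union of the resulting strata is the Hecke stack $\Hck_P$ \cite[\S VI.3]{FS}. Excision gives an increasing filtration. Now factor the map from $\Hck_P$ to the second $P$-bundle as
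\[ \Hck_P\to\Hck_M\times_{\Bun_M}\Bun_P\to\Bun_P\times(\Div^1)^I. \]
The first arrow is a twisted form of $\Gr_P\to\Gr_M$, so it pushes $\mc S_U$ to its constant term. By \cite[\S\S VI.7, VI.9, VI.11]{FS}, this is the Satake sheaf of the restriction of $U$ to $\LL M^I$, up to a shift and Tate twists, compatibly with fusion. The shift is proportional to $d$. The Tate twist at each leg is proportional to the change of degree at that leg, so twisting $A$ by a suitable power of $\delta_P$ removes it. The projection formula now identifies the graded pieces.

This construction takes place over $(\Div^1)^I$ and is compatible with fusion. At a geometric point of the diagonal, it is functorial in $V\in\Rep(\widehat G)$. This gives (1) and (2) for $\Eis_P$. For $\CT_P$ one exchanges the roles of $\mc E$ and $\mc E'$.

Reductions of degree $0$ of the trivial bundle are constant, and a $P$-bundle with trivial $M$-bundle is trivial. So (3) holds up to a twist by some fixed $\delta_P^a$. By (2) for $V$ trivial, $\Eis_P$ is compatible with Fargues--Scholze parameters. So is $I_P$ \cite[Corollary IX.7.3]{FS}. Comparing the two on $\sigma\otimes\delta_P^s$ for $s\gg0$ gives $a=0$.
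\end{proof}

\begin{remark}\label{rem:signs}
The direction in which Hecke operators move degrees matters below, so we check it for $\GL_2$. The constant sheaf on the stack of bundles $\mc L\subset\mc E$ with $\deg\mc L=\deg\mc E=0$ pushes forward to $C^\infty(\mathbb P^1(F))=|\cdot|^{-1/2}\times|\cdot|^{1/2}$. Apply the Hecke operator given by modifications $\mc E\subset\mc E'$ of length one. For fixed $\mc L'\subset\mc E'$, those $\mc E$ with $\deg\mc L=\deg\mc L'-1$ form an affine line. It contributes the Weil character $\Ql(-1)(\frac12)=|\cdot|^{-1/2}$. Thus raising the degree of the first block produces the parameter of the first block.
\end{remark}

\begin{lemma}\label{lem:push}
Let $\lambda_M$ have image $\lambda$. Let $A\in\mc D_{\lambda_M}$ be supported in degree $e$, and assume that $\Eis_P(A)\in\mc D_\lambda$. Let $W\in\mc V_\lambda$ have all its degrees at $\lambda_M$ at least $d$. Then $W\star\Eis_P(A)$ is supported on bundles having a reduction to $P$ of degree at least $e+d$.
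\end{lemma}

\begin{proof}
Write $W$ as the image of an idempotent on some $V\in\Rep(\widehat G)$. Choose an elementary covariant $f$ congruent to this idempotent modulo a high power of $\mf m$. Then $f$ acts on $T_V\Eis_P(A)$ as the projector onto $W\star\Eis_P(A)$.

Let $j<d$. The endomorphism $f_M$ of $V^j$ vanishes at $\lambda_M$, and hence so do the non-leading coefficients of its characteristic polynomial. By Cayley--Hamilton, $f_M$ is nilpotent on $T_{V^j}A$.

Now take the stalk at a bundle with no reduction of degree $\geq e+d$. Only the graded pieces $\Eis_P(T_{V^j}A)$ with $j<d$ contribute to it. So $f$ is both nilpotent and idempotent on this stalk, and therefore zero.
\end{proof}

The next lemma is a version of Boyer's trick \cite{Boy}.

\begin{lemma}\label{lem:boyer}
Let $G$ be $\U_n$ or $\Res_{E/F}\GL_n$, let $\pi$ be an irreducible representation of $G(F)$, and let $b$ be non-basic with $(T_{\std}\pi)_b\neq0$. There is a maximal parabolic subgroup $P$ with the following properties.
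\begin{enumerate}
\item Each irreducible constituent of $(T_{\std}\pi)_b$, extended by zero, has the form $\Eis_P(A)$. Here $A$ is an irreducible representation on a stratum of positive degree, and its Fargues--Scholze parameter is that of a constituent of $r_P(\pi)$.
\item Each eigenvalue of Frobenius on $(T_{\std}\pi)_b$ is an eigenvalue of Frobenius on $\phi_\tau$, for some constituent $\tau\otimes\pi_0$ of $r_P(\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $G$-bundles as vector bundles of rank $n$ on the curve for $E$, with a Hermitian form in the unitary case. The bundle $\mc E_b$ is a modification of the trivial bundle $\mc E$, and $\mc E_b/(\mc E\cap\mc E_b)$ has length one. Let $\mc E_b^+$ be the part of $\mc E_b$ with positive slopes. It is nonzero, and it is isotropic in the unitary case. The corresponding subbundle of $\mc E$ has degree at least $\deg\mc E_b^+-1\geq0$. So that subbundle has degree $0$ and is constant, and $\deg\mc E_b^+=1$.

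It follows that $\mc E_b^+$ is stable and defines the Harder--Narasimhan reduction of $\mc E_b$, to a maximal parabolic subgroup $P$ of $G$. Let $b_M$ be the associated $M$-bundle. Its degree is the largest degree $d>0$ that occurs in $\std$, and $\std^d$ is the standard representation of the first factor of $M$.

The preimage of $\Bun_M^{b_M}$ under $\mf q$ maps isomorphically onto $\Bun_G^b$. Hence each irreducible representation on $\Bun_G^b$ is $\Eis_P(A)$ for an irreducible $A$ on $\Bun_M^{b_M}$. For the same reason, $\CT_P(B)_{b_M}$ is $B_b$ up to a fixed shift and twist by a character, functorially in $B$. In particular $\CT_P(\Eis_PA)_{b_M}$ is a shift of $A\otimes\kappa$ for a fixed character $\kappa$.

Next, $\CT_P(\pi)$ vanishes in positive degrees. In degree $0$ it is $r_P(\pi)\otimes\kappa'$ on the trivial stratum, for a fixed character $\kappa'$. Twisting by $\kappa$ or $\kappa'$ does not change Fargues--Scholze parameters for $M$. To see this, apply Proposition \ref{prop:filtration} (2) for $V$ trivial to $A\otimes\delta_P^s$ and to $I_P(\sigma\otimes\delta_P^s)$. It shows that the twist does not change the parameters for $G$, and for $s\gg0$ the blocks of $M$ are separated by their exponents.

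In degree $d$, only one graded piece of $\CT_P(T_{\std}\pi)$ is nonzero, namely a shift of $T_{\std^d}(r_P(\pi)\otimes\kappa')$. This gives (1), because Hecke operators preserve Fargues--Scholze parameters. It gives (2) by Cayley--Hamilton for Frobenius acting on $\std^d$.
\end{proof}

\subsection{Unitary Shimura Varieties}

The following proposition collects what we need from the cohomology of Shimura varieties.

\begin{proposition}\label{prop:global}
Let $p$ be odd, let $G=\U_n$ with $n\geq2$, and let $b$ be the non-trivial basic element. Let $\pi'$ be a square-integrable representation of $G_b(F)$. There is $\mc F\in\mc D(G)$ such that
\begin{enumerate}
\item $\pi'$ is a direct summand of $\mc F_b$;
\item $(T_{\std^\vee}\mc F)_1$ is an admissible representation in degree $0$ on which the action of $W_E$ is pure.
\end{enumerate}
\end{proposition}

\begin{proof}
We globalize as in \cite{Peng} and \cite[\S7]{DvHKZ}. Choose a CM extension $\mathbf E/\mathbf F$ with $\mathbf F\neq\Q$, and a place $v$ at which its completion is $E/F$. Choose a Hermitian space over $\mathbf E$ that gives $G$ at $v$, has signature $(n-1,1)$ at one real place, and is definite at the others. Let $\mathbf G$ be the restriction of scalars to $\Q$ of its unitary group. The associated Shimura variety $\mathrm{Sh}$ is proper of dimension $n-1$ and of abelian type. We choose the $p$-adic embedding so that the Hodge cocharacter is supported at $v$. Let $\mathbf I$ be the definite inner form of $\mathbf G$ that is $G_b$ at $v$ and agrees with $\mathbf G$ at the other finite places.

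By \cite{Shin}, $\pi'$ is the component at $v$ of an automorphic representation of $\mathbf I$ that has regular weight and is a twist of Steinberg at an auxiliary split place. Let $\mc L$ be the corresponding local system, and let $\mf n$ be the corresponding maximal ideal of the unramified Hecke algebra. Fix a small level away from $v$, and take infinite level at $v$.

By \cite[Theorem I]{DvHKZ}, the Shimura variety is the fibre product over $\Bun_G$ of the Igusa stack and the flag variety. (At the other places above $p$ the bundle is trivial, and we take invariants under the level.) The local system $\mc L$ descends to the Igusa stack. Let $\mc F$ be its direct image on $\Bun_G$, localized at $\mf n$. Base change gives a $G(F)\times W_E$-equivariant isomorphism
\[ (T_{\std^\vee}\mc F)_1\simeq R\Gamma(\mathrm{Sh},\mc L)_{\mf n}[n-1](\tfrac{n-1}2). \]
The choice between $\std$ and $\std^\vee$ is immaterial here. They are conjugate under $W_F$, and this conjugation preserves purity.

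By the endoscopic classification and \cite{KSZ}, as worked out in \cite{Peng} and \cite[\S7]{DvHKZ}, the right-hand side lies in degree $0$. Moreover, each of its irreducible Galois constituents is, up to duality, the $n$-dimensional representation of weight $0$ attached to the cuspidal base change of our automorphic representation. That representation is pure at $v$ \cite{TY,Car}. This proves (2).

Basic uniformization holds for $\mathrm{Sh}$ because $p$ is odd \cite{ShenWu}; the unramified case is \cite{Shen}. It identifies $\mc F_b$ with the localization at $\mf n$ of the space of algebraic automorphic forms on $\mathbf I$ of our weight and level. This is a semisimple representation of $G_b(F)$ containing $\pi'$, which proves (1).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

We first prove part (2). For part (1) we treat in turn the square-integrable representations of general linear groups, those of unitary groups, and arbitrary representations.

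\subsection{Standard Modules}

Let $\Pi=\tau_1\times\dots\times\tau_t\rtimes\pi_0$ be the standard module of $\pi$, and put $\lambda=\phi_\pi^{\semis}$. By \eqref{eq:ss} and compatibility with parabolic induction, $\Pi\in\mc D_\lambda$. Hence $\Supp(\Pi)\subset Z_\lambda$.

Fix $\rho$, of exponent $y$, and $k\geq1$. Let $r$ be the number of segments of $\phi_\pi$ containing both $\rho$ and $\rho(k)$. This is the rank of $N^k:\std_\rho\to\std_{\rho(k)}$ at $\phi_\pi$, and we must show that the rank is at most $r$ on $\Supp(\Pi)$. Every point of $Z$ is conjugate self-dual. So the rank is unchanged when $\{\rho,\dots,\rho(k)\}$ is replaced by its conjugate dual, and we may assume $2y+k\geq0$.

Let $\mc S$ be the multiset of segments of $\phi_\pi$ of the form $\{\rho(i),\dots,\rho(j)\}$, with integers $i>0$ and $j\geq k$. If $\mc S$ is empty, then $\std_{\rho(k)}$ has rank $r$ and we are done. Otherwise, the members of $\mc S$ have positive centre, so they are among the segments of $\tau_1,\dots,\tau_t$.

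A segment of $\phi_\pi$ that is linked to a member of $\mc S$ and has larger centre has both ends larger, so it also lies in $\mc S$. Representations with unlinked segments commute under $\times$ \cite[Theorem 9.7]{Zel}. We can therefore move the members of $\mc S$ to the front. This gives $\Pi=I_P(\sigma)$ with $P$ maximal, where the first factor of $\sigma$ is the product of the $\tau_j$ with segment in $\mc S$. All constituents of $\sigma$ have the same parameter $\lambda_M$.

At $\lambda_M$, the segments in $\mc S$ have positive degree, their conjugate duals have negative degree, and the others have degree $0$. We note two consequences.
\begin{itemize}
\item No member of $\mc S$ contains $\rho$. So all degrees of $\std_\rho$ are $\leq0$.
\item The conjugate dual of a member of $\mc S$ has all exponents $<-y\leq y+k$, so it does not contain $\rho(k)$. So all degrees of $\std_{\rho(k)}$ are $\geq0$. Its part of degree $0$ has dimension $r$, since a segment containing $\rho(k)$ lies outside $\mc S$ exactly when it contains $\rho$.
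\end{itemize}
Hence all degrees of
\[ W=\textstyle\bigwedge^{r+1}\std_\rho^\vee\otimes\bigwedge^{r+1}\std_{\rho(k)} \]
are strictly positive. By Lemma \ref{lem:push}, $(W\star\Pi)_1=0$, and so $\Hom(\Pi,W\star\Pi)=0$. In particular the section $\bigwedge^{r+1}N^k$ of $W$ acts by zero on $\Pi$. By \eqref{eq:vanish} it vanishes on $\Supp(\Pi)$. This proves Theorem \ref{thm:main} (2). \qed

\subsection{Square-Integrable Representations of General Linear Groups}

\begin{definition}\label{def:good}
Let $\sigma$ be an essentially square-integrable representation of $M(F)$, and put $\lambda=\phi_\sigma^{\semis}$. We call $\sigma$ \emph{good} if there are a line bundle $L\in\mc V_\lambda$ and a section $\vartheta:\mathbf 1\to L$ such that
\begin{enumerate}
\item[(a)] the non-vanishing locus of $\vartheta$ in $Z_\lambda$ is the conjugacy class of $\phi_\sigma$;
\item[(b)] for all $m\geq1$, the map $\vartheta^m\star\sigma:\sigma\to(L^m\star\sigma)_1$ is a split monomorphism in the derived category of $M(F)$.
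\end{enumerate}
\end{definition}

Hecke operators are compatible with products of groups \cite[\S IX.6]{FS}, so an exterior tensor product of good representations is good. The symmetry of $L\otimes L$ is the identity, so $\vartheta\star(L\star A)=L\star(\vartheta\star A)$. We use this without further comment.

\begin{proposition}\label{prop:GL}
Every essentially square-integrable representation $\tau$ of $\GL_n(E)$ is good.
\end{proposition}

\begin{proof}
Let $\{\rho,\dots,\rho(k)\}$ be the segment of $\tau$. The bundles $L_-=\std_\rho$ and $L_+=\std_{\rho(k)}$ have rank one. Put $L=L_+\otimes L_-^{-1}$ and $\vartheta=N^k$. Condition (a) holds because $\lambda$ is multiplicity free. Condition (b) is clear for $k=0$, so assume $k>0$.

Let $Q$ be the cone of $N^k:L_-\star\tau\to L_+\star\tau$. The basic stalk of $T_{\std}\tau$ is computed by the Lubin--Tate tower. By the dual form of \cite[Th\'eor\`eme A]{Dat}, it is the tensor product of the Jacquet--Langlands transfer of $\tau$ with $\phi_\tau$, monodromy included. So $Q$ has no basic stalk.

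Each nonzero Jacquet module of $\tau$ along a maximal parabolic subgroup has $\rho(k)$ in its first block and $\rho$ in its second \cite[Proposition 9.5]{Zel}. By Lemma \ref{lem:boyer}, $Q$ is thus a finite extension of shifts of sheaves $\Eis_P(A)$ with $A$ of positive degree, where both $L_+$ and $L_-^{-1}$ have positive degree at the parameter of $A$.

The cone of $L^m\star\tau\to L^{m+1}\star\tau$ is $(L_+^m\otimes L_-^{-m-1})\star Q$. For $m\geq0$ it has no basic stalk, by Lemma \ref{lem:push}. Hence $\tau\to(L^m\star\tau)_1$ is an isomorphism for all $m$.
\end{proof}

\subsection{Square-Integrable Representations of Unitary Groups}

\begin{proposition}\label{prop:U}
For $p$ odd, every square-integrable representation of $\U_n(F)$ is good.
\end{proposition}

\begin{proof}
Let $\phi$ be a discrete parameter and $\lambda=\phi^{\semis}$. Put
\[ L=\bigotimes_{y>0}\bigl(\det\std_y\otimes\det\std_{-y}^{-1}\bigr)^{2y},\qquad
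\vartheta=\bigotimes_{y>0}\det\bigl(N^{2y}:\std_{-y}\to\std_y\bigr)^{2y}. \]
The section $\vartheta$ is nonzero exactly at the pure points of $Z_\lambda$. The Frobenius-semisimplification of such a point is conjugate to $\phi$. The unipotent part of its Frobenius then lies in a conjugate of the finite group $S_\phi$, so it is trivial. This proves (a). Condition (b) is clear for $n=1$. For $n\geq2$ we prove it for all members of $\Pi_\phi$ at once.

\medskip
\emph{Step 1: sheaves that go to infinity.} Let $\mc C\subset\mc D_\lambda$ consist of those $A$ such that, for each $b$, we have $(L^m\star A)_b=0$ for $m\gg0$. This is a thick subcategory. It is stable under $\mc V_\lambda$, because each stalk of $T_VA$ depends on only finitely many strata. So $\mc V_\lambda$ acts on the Verdier quotient $\mc D_\lambda/\mc C$.

Let $P$ be maximal, and let $\lambda_M$ be a positive parameter with image $\lambda$. Let $d,0,-d$ be the degrees of $\std$, and let $m_y$ be the dimension of the part of exponent $y$ in the first block of $\lambda_M$. The degree of $L$ at $\lambda_M$ is
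\[ d\sum_y2y\,(m_y-m_{-y})=4d\sum_yy\,m_y>0. \]
The reductions of a given bundle have bounded degree. So Lemma \ref{lem:push} shows that $\mc C$ contains the positive induced representations with parameter $\lambda$, on both basic strata. It also contains each sheaf $\Eis_P(A)\in\mc D_\lambda$ as in Lemma \ref{lem:boyer} for which $A$ has positive parameter.

\medskip
\emph{Step 2: $\chi(B,A)=0$ for all $B\in\mc D_\lambda$ and $A\in\mc C$.} The functor $L\star-$ is an equivalence, so $\chi(B,A)=\chi(L^m\star B,L^m\star A)$. For large $m$ the sheaf $L^m\star A$ has no basic stalk. It therefore suffices to show that $\chi(B,\sigma)=0$ for all $B\in\mc D_\lambda$ and every irreducible $\sigma$ on a non-basic stratum $b$.

We deform $\sigma$, as one does for induced representations in \cite[\S III.4]{SS}. The group $G_b(F)$ has a non-constant family of unramified characters $\xi_z$, for $z\in\Ql^\times$. The compact generators of $\mc D(G)$ corepresent invariants of stalks under compact open subgroups \cite[\S VII.7]{FS}. Since $B$ is compact, the complexes $\RHom(B,\sigma\otimes\xi_z)$ are the fibres of a perfect complex over $\Ql[z^{\pm1}]$. So their Euler characteristic is constant. For general $z$ the parameter of $\sigma\otimes\xi_z$ is not $\lambda$, and the complex vanishes.

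\medskip
\emph{Step 3: one Hecke operator.} Let $\pi_+\in\Pi_\phi$ be strongly positive, as in Theorem \ref{thm:classical} (4). Take its stratum as the base point, and let $b$ be the other basic element. For $y>0$ we claim that
\begin{equation}\label{eq:N}
N^{2y}:\std_{-y}\star\pi_+\longrightarrow\std_y\star\pi_+
\end{equation}
is a split monomorphism in $\mc D_\lambda/\mc C$.

Let $C_{-y}$ and $C_y$ be the stalks at $b$ of the two sides. By Lemma \ref{lem:boyer} (2) and strong positivity, only positive exponents occur in the non-basic stalks of $T_{\std}\pi_+$. Hence $\std_{-y}\star\pi_+=C_{-y}$. By Lemma \ref{lem:boyer} (1) and Step 1, the cone of $C_y\to\std_y\star\pi_+$ lies in $\mc C$. By Lemma \ref{lem:tempered} (1), the map \eqref{eq:N} is therefore isomorphic in the quotient to $C_{-y}^\natural\to C_y^\natural$. So it is enough to show that
\begin{equation}\label{eq:surj}
\Hom(C_y,\pi'[j])\longrightarrow\Hom(C_{-y},\pi'[j])
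\end{equation}
is surjective for all $j$ and all $\pi'\in\Pi_\phi$ on the stratum $b$.

Take $\mc F$ as in Proposition \ref{prop:global} for $\pi'$, and put $H=(T_{\std^\vee}\mc F)_1$. By adjunction,
\[ \RHom(\std_{\pm y}\star\pi_+,\mc F)=\RHom(\pi_+,H_{\mp y}). \]
Under this identification, \eqref{eq:N} induces $\pm N^{2y}:H_{-y}\to H_y$, which is an isomorphism by purity. Thus every map $\std_{-y}\star\pi_+\to\mc F[j]$ factors through \eqref{eq:N}.

Now let $u:C_{-y}\to\pi'[j]$ be given. Composing it with $\pi'\to\mc F$ gives a map from $C_{-y}=\std_{-y}\star\pi_+$ to $\mc F[j]$. Factor this map through \eqref{eq:N}, take stalks at $b$, and project $\mc F_b$ onto $\pi'$. The result is a preimage of $u$ under \eqref{eq:surj}. This proves the claim.

\medskip
\emph{Step 4: the cone of $\vartheta\star\pi_+$ lies in $\mc C$.} We work in $\mc D_\lambda/\mc C$. Consider the morphisms $u$ of $\mc V_\lambda$ for which $u\star\pi_+$ is a split monomorphism. This class is stable under composition, under direct summands, and under tensoring with an identity morphism. So it is stable under tensor products and exterior powers. By Step 3 it contains $\vartheta$.

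Let $q:L\star\pi_+\to Q$ be the cone of $\vartheta\star\pi_+$. It has a section $s$. We have
\[ (\vartheta\star Q)\circ q=L\star\bigl(q\circ(\vartheta\star\pi_+)\bigr)=0, \]
so $\vartheta\star Q=0$. It follows that
\[ \bigl(L\star(\vartheta\star\pi_+)\bigr)\circ s=(L\star s)\circ(\vartheta\star Q)=0. \]
The first factor on the left is a split monomorphism. Hence $s=0$, and $Q=0$ in the quotient.

\medskip
\emph{Step 5: the whole packet.} Let $\pi\in\Pi_\phi$, on the basic stratum $c$. By Theorem \ref{thm:HKW}, choose $V$ with $\chi(\pi,T_V\pi_+)\neq0$. By Step 4, the cone of $\vartheta\star T_V\pi_+$ lies in $\mc C$. Put $A=L^{m_0}\star T_V\pi_+$ with $m_0$ large. By the definition of $\mc C$,
\begin{equation}\label{eq:iso}
\vartheta^m\star A:A_c\longrightarrow(L^m\star A)_c\quad\text{is an isomorphism for all $m\geq0$.}
\end{equation}
By Step 2 we also have $\chi(\pi,A)=\chi(\pi,T_V\pi_+)\neq0$.

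Let $I$ be a positive induced representation on the stratum $c$ with parameter $\lambda$, and let $u:I[j]\to A$ be any map. By Step 1, $(L^m\star I)_c=0$ for large $m$, and then $\vartheta^m\star I=0$. By naturality $(\vartheta^m\star A)\circ u=0$, so $u=0$ by \eqref{eq:iso}. Lemma \ref{lem:tempered} (2) now shows that $A_c$ is a direct sum of shifts of members of $\Pi_\phi$. Since $\chi(\pi,A)\neq0$, some $\pi[j]$ is a summand.

Let $\iota:\pi[j]\to A$ be the corresponding map. We have
\[ (L^m\star\iota)\circ(\vartheta^m\star\pi[j])=(\vartheta^m\star A)\circ\iota. \]
By \eqref{eq:iso}, the right-hand side is a split monomorphism on stalks at $c$. Hence so is $\vartheta^m\star\pi$. This is (b).
\end{proof}

\subsection{Arbitrary Representations}

\begin{theorem}\label{thm:lower}
Let $p$ be odd and $G=\U_n$. Let $P$ be a parabolic subgroup with Levi factor $M$, and let $\sigma$ be an essentially square-integrable representation of $M(F)$. If a smooth representation $\Pi$ admits a nonzero map $u:\Pi\to I_P(\sigma)$, then the image of $\phi_\sigma$ lies in $\Supp(\Pi)$.
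\end{theorem}

\begin{proof}
Let $f:Z\to V$ be a covariant with $f(\phi_\sigma)\neq0$. We must show that $f\star\Pi\neq0$. By naturality,
\[ T_V(u)\circ(f\star\Pi)=(f\star I_P(\sigma))\circ u. \]
So it suffices to show that $f\star I_P(\sigma)$ is a split monomorphism on stalks at $1$. This map depends only on the restriction of $f$ to one component of $Z$, so we may assume that $f$ is elementary.

By Propositions \ref{prop:GL} and \ref{prop:U}, $\sigma$ is good. Take $L$ and $\vartheta$ as in Definition \ref{def:good}, for the group $M$, and choose $a\geq1$ such that $\mf m^a$ kills $\sigma$. The covariant $f_M$ takes values in $V^0$. Let $J$ be the ideal generated by its coordinates in the coordinate ring of $Z^1(W_F,\widehat M)$ modulo $\mf m^a$. By (a), $\vartheta$ vanishes on the zero locus of $J$. By the Nullstellensatz, $\vartheta^m\in JL^m$ for some $m$. Since $\widehat M$ is linearly reductive, there is a morphism $g:V^0\to L^m$ with
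\[ g\circ f_M\equiv\vartheta^m\pmod{\mf m^a}. \]
By (b), $f_M\star\sigma:\sigma\to(T_{V^0}\sigma)_1$ is therefore a split monomorphism.

Now use the increasing filtration of $T_VI_P(\sigma)$ from Proposition \ref{prop:filtration}. The graded pieces with $d>0$ have zero stalk at $1$. So there is a map from $(T_VI_P(\sigma))_1$ to the stalk of the piece with $d=0$. By parts (2) and (3) of that proposition, the composite
\[ I_P(\sigma)\xrightarrow{\ f\star I_P(\sigma)\ }(T_VI_P(\sigma))_1\longrightarrow I_P\bigl((T_{V^0}\sigma)_1\bigr) \]
is $I_P(f_M\star\sigma)$. This is a split monomorphism, and hence so is the first arrow.
\end{proof}

Suppose now that $\Pi$ has $\pi$ as a quotient. Composing with the embedding of Theorem \ref{thm:classical} (3) gives a nonzero map $\Pi\to I_P(\sigma)$, where $\phi_\sigma$ has image $\phi_\pi$. So Theorem \ref{thm:lower} gives Theorem \ref{thm:main} (1), and $\phi_\pi\in\Sigma(\pi)$. The standard module has $\pi$ as a quotient, so part (2) shows that $\phi'\preceq\phi_\pi$ for all $\phi'\in\Sigma(\pi)$. This completes the proof of Theorem \ref{thm:main}. \qed

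\section{Applications}\label{s:applications}

We assume throughout this section that $p$ is odd.

\subsection{The Whittaker Sheaf}

\begin{proof}[Proof of Theorem \ref{thm:whittaker}]
A Frobenius-semisimple parameter $\phi$ is the image of an essentially discrete parameter of some Levi subgroup $M$. The packet of the latter has a generic member for each Whittaker datum \cite[Theorem 2.5.1 (6)]{CZ}. By heredity of Whittaker models, it has a member $\sigma$ with $\Hom(\mc W_\psi,I_P(\sigma))\neq0$. So $\phi\in\Supp(\mc W_\psi)$, by Theorem \ref{thm:lower}.

The Frobenius-semisimple points are dense in $Z$. To see this, fix the restriction of a parameter to inertia. Write its centralizer in $\widehat G$ as $H=H_r\ltimes H_u$, where $H_u$ is the unipotent radical and $H_r$ centralizes an $\mf{sl}_2$-triple through $N$. Each component of the variety of possible Frobenius elements has the form $H^\circ\Phi$, where $\Phi$ comes from a bounded parameter of $W_F\times\SL_2$ with this triple. The eigenvalues of $\Phi$ on the Lie algebra of $H_u$ have absolute value different from $1$. So a general element of $H^\circ\Phi$ is conjugate under $H_u$ to a general element of $H_r^\circ\Phi$, which is semisimple.

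Hence $\Supp(\mc W_\psi)=Z(\Ql)$. The scheme $Z$ is reduced \cite{DHKM}, so a covariant that acts by zero on $\mc W_\psi$ is zero. Maps $C_V\to C_{V'}$ are covariants with values in $V^\vee\otimes V'$, and the last assertion follows by adjunction.
\end{proof}

\subsection{Unitary Similitude Groups}

Let $n$ be odd. An irreducible representation $\tilde\pi$ of $\GU_n(F)$ restricts to an irreducible representation $\pi$ of $\U_n(F)$. Its classical parameter is the unique one whose projections to the $L$-groups of $\U_n$ and of the centre are $\phi_\pi$ and the parameter of the central character \cite[\S2.2]{BMHN}. The Fargues--Scholze correspondence is compatible with central characters \cite[Theorem I.9.6]{FS}. So Theorem \ref{thm:main} also recovers the full parameter for these groups.

\begin{corollary}
The classical parameter of $\tilde\pi$ is the unique parameter of $\GU_n$ whose projection to the $L$-group of the centre is that of $\phi^{\FS}_{\tilde\pi}$, and whose projection to $\LL\U_n$ is the largest Frobenius-semisimple element of $\Sigma(\pi)$.
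\end{corollary}

\begin{thebibliography}{DvHKZ}

\bibitem[BMHN]{BMHN} A. Bertoloni Meli, L. Hamann and K. H. Nguyen, \emph{Compatibility of the Fargues--Scholze correspondence for unitary groups}, Math. Ann. \textbf{390} (2024).

\bibitem[BMK]{BMK} A. Bertoloni Meli and T. Koshikawa, \emph{Cuspidal sheaves on the stack of $L$-parameters}, arXiv:2611.00220.

\bibitem[Boy]{Boy} P. Boyer, \emph{Mauvaise r\'eduction des vari\'et\'es de Drinfeld et correspondance de Langlands locale}, Invent. Math. \textbf{138} (1999).

\bibitem[BG]{BG} A. Braverman and D. Gaitsgory, \emph{Deformations of local systems and Eisenstein series}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).

\bibitem[CZ]{CZ} R. Chen and J. Zou, \emph{Local Langlands correspondence for unitary groups via theta lifts}, Represent. Theory \textbf{25} (2021).

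\bibitem[DvHKZ]{DvHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem[Dat]{Dat} J.-F. Dat, \emph{Th\'eorie de Lubin--Tate non-ab\'elienne et repr\'esentations elliptiques}, Invent. Math. \textbf{169} (2007).

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Moduli of Langlands parameters}, J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque \textbf{346} (2012).

\bibitem[GHS]{GHS} W. T. Gan, M. Harris and W. Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R. Beuzart-Plessis, Forum Math. Pi \textbf{12} (2024).

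\bibitem[Ham]{Ham} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, preprint, 2022.

\bibitem[HHS]{HHS} L. Hamann, D. Hansen and P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, preprint, 2024.

\bibitem[HI]{HI} L. Hamann and N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, preprint, 2024.

\bibitem[HKW]{HKW} D. Hansen, T. Kaletha and J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi \textbf{10} (2022).

\bibitem[HM]{HM} D. Hansen and L. Mann, \emph{The categorical local Langlands conjecture}, preprint, 2026.

\bibitem[Hel]{Hel} E. Hellmann, \emph{On the derived category of the Iwahori--Hecke algebra}, Compos. Math. \textbf{159} (2023).

\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin and P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.

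\bibitem[KSZ]{KSZ} M. Kisin, S. W. Shin and Y. Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381.

\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[Mey]{Mey} R. Meyer, \emph{Homological algebra for Schwartz algebras of reductive $p$-adic groups}, in Noncommutative geometry and number theory, Aspects Math. E37, Vieweg, 2006.

\bibitem[M{\oe}]{Moe} C. M{\oe}glin, \emph{Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. \textbf{233} (2007).

\bibitem[MR]{MR} C. M{\oe}glin and D. Renard, \emph{Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-d\'eploy\'es}, in Lecture Notes in Math. 2221, Springer, 2018.

\bibitem[MT]{MT} C. M{\oe}glin and M. Tadi\'c, \emph{Construction of discrete series for classical $p$-adic groups}, J. Amer. Math. Soc. \textbf{15} (2002).

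\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. \textbf{235} (2015).

\bibitem[Pen]{Peng} H. Peng, \emph{Fargues--Scholze correspondence and endoscopic classification for special orthogonal and unitary groups}, arXiv:2503.04623.

\bibitem[SS]{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).

\bibitem[Sch]{Sch} P. Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.

\bibitem[She]{Shen} X. Shen, \emph{On some generalized Rapoport--Zink spaces}, Canad. J. Math. \textbf{72} (2020).

\bibitem[SW]{ShenWu} X. Shen and P. Wu, \emph{On $p$-adic uniformization of Shimura varieties}, arXiv:2611.40550.

\bibitem[Shi]{Shin} S. W. Shin, \emph{Automorphic Plancherel density theorem}, Israel J. Math. \textbf{192} (2012).

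\bibitem[TY]{TY} R. Taylor and T. Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem[Zel]{Zel} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980).

\bibitem[Zhu]{Zhu} X. Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\end{thebibliography}

\end{document}
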